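# Generic soliton resolution, and scattering without repulsivity, for the inhomogeneous NLS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu+\Delta u=V(x)u+a(x)|u|^pu$ in all dimensions $d\ge2$ and for all energy-subcritical powers. For a Baire-generic decaying coefficient $a$, we prove that every solution which neither emits nor receives radiation is a standing wave. It follows that every solution bounded in $H^1$, with no size or symmetry restriction, approaches the sum of a free wave and the set of standing waves. In the defocusing case with $V=0$, this gives large-data scattering for generic $a\geq 0$, with no repulsivity assumption.

## 1. Introduction

Let $d\ge2$ and $2^*=2d/(d-2)$, with $2^*=\infty$ if $d=2$. Fix $0<p<2^*-2$ and put $q=p+2$. We consider

$$i\partial_tu+\Delta u=V(x)u+a(x)|u|^pu,\qquad u(0)\in H^1(\mathbb R^d),\tag{1}$$

where $V$ is real, Lipschitz and compactly supported, possibly zero. The conserved energy is

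$$E(u)=\int\tfrac12|\nabla u|^2+\tfrac12V|u|^2+\tfrac1q a|u|^q .$$

### Previous results

**Scattering.** For $V=0$ and $a\ge0$, large-data scattering is known under the repulsivity condition $x\cdot\nabla a\le0$, which a Morawetz estimate requires. This is due to Baker [1] for $d=2$, Baker–Murphy [2] for $d=1$, and Watanabe [3] for $d=3$. Lafontaine–Shakarov [4] treat non-repulsive coefficients by adding damping where repulsivity fails. Harrop-Griffiths–Killip–Vişan [5] treat one-dimensional coefficients that are sufficiently concentrated, depending on the data.

**Soliton resolution.** When standing waves exist, one expects bounded solutions to split into standing waves and radiation. For large data, Tao [6] constructed compact attractors in high dimensions. Decompositions into a free part and a localized or weakly localized part are proved in [7, 8, 9], and [10, 11] contain recent related results. These works do not identify the non-dispersing part as a standing wave. That identification is known for small data or near special solutions (for example [12]), and for integrable or self-dual models; see the review in [11].

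Komech [13] conjectured global attraction to standing waves for *generic* $U(1)$-invariant equations. Komech and Komech proved attraction for Klein–Gordon fields with polynomial point or mean-field nonlinearities. They note in [14] that their method breaks down both for the Schrödinger equation and for non-polynomial nonlinearities.

The two problems share one obstacle: classifying the solutions that do not radiate.

### Results

A solution of (1) that is bounded in $H^1$ for $t\in\mathbb R$ is **nonradiative** if $e^{-it\Delta}u(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$. Every solution with precompact orbit is nonradiative, including every periodic or quasi-periodic one.

Call $a$ **rigid** (for the given $V$) if every nonradiative solution is a standing wave $e^{i\mu t}Q(x)$ with $\mu\ge0$. Let $\mathcal S\subset H^1$ be the set of profiles $Q$ of such standing waves, including $0$.

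Let $\mathcal A$ be either the real Schwartz space or the completion of the real $C_c^\infty$ functions in the norm $\sum_{|\alpha|\le k}\|\langle x\rangle^\sigma\partial^\alpha a\|_\infty$, for any fixed $k\ge1$ and $\sigma\ge2$. Put $\mathcal A_\pm=\{a\in\mathcal A:\pm a\ge0\}$.

**Theorem 1 (Rigidity).**

(a) There is a smooth $b\ge0$, supported in $\{|x|\le1\}$ and depending only on $d$ and $p$, with the following property. For all bounded real $V$ and $a_0$ with compact support in $\{x_1\le-2\}$, and all real $\lambda\neq0$, the coefficient $a_0+\lambda b$ is rigid.

(b) For each $V$, the rigid coefficients form a dense $G_\delta$ subset of each of $\mathcal A$, $\mathcal A_+$ and $\mathcal A_-$.

**Theorem 2 (Soliton resolution).** Let $a\in\mathcal A$ be rigid, and let $u$ solve (1) with $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. (This bound is automatic if $a\ge0$ or $p<4/d$.) Then there are $u_+\in H^1$ and an $H^1$-bounded family $Q(t)\in\mathcal S$ such that, as $t\to\infty$,

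$$u(t)=e^{it\Delta}u_++Q(t)+\varepsilon(t),\qquad \|\nabla\varepsilon(t)\|_2+\|\varepsilon(t)\|_s\to0\quad(2<s<2^*).$$

All the $Q(t)$ have energy $E(u)-\frac12\|\nabla u_+\|_2^2$. If $d\ge5$, then also $\|\varepsilon(t)\|_2\to0$.

**Theorem 3 (Defocusing case).**

(a) Let $V=0$. If $a\in\mathcal A_+$ is rigid, then every $H^1$ solution scatters in $H^1$ in both time directions. Moreover, for each $R$ there is a dense *open* set of $a\in\mathcal A_+$ for which all solutions with $\|u(0)\|_{H^1}\le R$ scatter.

(b) Suppose $-\Delta+V$ has at most one negative eigenvalue, counted with multiplicity, and $a\in\mathcal A_+\setminus\{0\}$ is rigid. Then for every solution one can take $Q(t)=e^{i\theta(t)}Q_\infty$ in Theorem 2, with a single profile $Q_\infty\ge0$.

**Scope.** Some exceptional set is necessary: $a=0$ is not rigid when $-\Delta+V$ has two distinct negative eigenvalues. I do not decide whether exceptional $a\ge0$ exist when $V=0$. The coefficient must decay, so the translation-invariant equation is not covered. In general, Theorem 2 gives convergence to a set of standing waves of one energy, and for $d\le4$ it does not exclude mass escaping at zero frequency.

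### Method

If $a$ has compact support, a nonradiative solution has only nonnegative time frequencies outside the supports of $a$ and $V$. There, $t\mapsto u(t,x)$ lies in the Hardy algebra $H^\infty$.

Suppose rigidity fails on an open set of coefficients. We add tiny bumps to $a$ in the exterior and examine the field next to them. This produces a solution for which $|u|^pu$ also lies in $H^\infty$, and each repetition gains another factor $|u|^p$. Weierstrass approximation and boundary uniqueness in $H^\infty$ then force $|u|$ to be independent of time in the exterior. A separate argument shows that such a solution is a standing wave.

Studying the time spectrum of limit trajectories is an idea of Komech and Komech [14]. The principle that generic perturbations make localized oscillations radiate goes back to Sigal [15]. The bumps were suggested by the linear phenomenon that "corners always scatter" [16].

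**Notation and standard tools.** Put $L=i\partial_t+\Delta$ and $\gamma=d/2-d/q\in(0,1)$, and let $B_r$ be the open ball of radius $r$ about $0$. We use the non-endpoint Strichartz estimates and the standard $H^1$ local theory, with conservation of mass and energy [17].

## 2. Nonradiative waves

A *wave of size at most $M$* is a function $u\in C(\mathbb R;L^2)$ with

$$\sup_t\|u(t)\|_{H^1}\le M,\qquad \|\langle x\rangle^2Lu\|_{L^\infty_tL^{q'}_x}\le M .$$

It is *nonradiative* if $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to\pm\infty$. Let $\mathcal X_M$ be the set of nonradiative waves of size at most $M$, with the metrizable topology of $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$. Convergence in $\mathcal X_M$ implies convergence in $C_{\rm loc}(\mathbb R;L^s_{\rm loc})$ for $s<2^*$, so one can pass to the limit in the nonlinearity.

**Lemma 2.1.** $\mathcal X_M$ is compact.

*Proof.* Since $\partial_tu$ is bounded in $H^{-1}$, the waves of size at most $M$ are uniformly Hölder continuous into $L^2$. They form a compact set by the Rellich and Arzelà–Ascoli theorems.

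Let $\phi$ have Fourier transform in $C_c^\infty(\mathbb R^d\setminus\{0\})$. Nonstationary phase gives $\|\langle x\rangle^{-2}e^{it\Delta}\phi\|_q\le C_\phi\langle t\rangle^{-2}$. Hence

$$\Big|\frac d{dt}\langle e^{-it\Delta}u(t),\phi\rangle\Big|\le C_\phi M\langle t\rangle^{-2}.\tag{2}$$

For nonradiative $u$ this gives $|\langle e^{-it\Delta}u(t),\phi\rangle|\lesssim_\phi M\langle t\rangle^{-1}$. This bound passes to limits, and such $\phi$ are dense in $L^2$. ∎

### The Hardy algebra

For $\psi\in C_c^\infty(\mathbb R)$ write $\hat\psi(t)=\int e^{-i\tau t}\psi(\tau)\,d\tau$. A bounded function $g$ has *spectrum in* a closed set $S$ if $\int g\hat\psi\,dt=0$ for all $\psi\in C_c^\infty(\mathbb R\setminus S)$. Thus $e^{i\mu t}$ has spectrum $\{\mu\}$.

Let $\mathcal H$ be the set of bounded continuous functions with spectrum in $[0,\infty)$. These are exactly the bounded continuous functions whose Poisson integral is holomorphic in the upper half-plane [18]. In particular:

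- $\mathcal H$ is an algebra.
- A continuous function that is a bounded pointwise limit of a sequence in $\mathcal H$ belongs to $\mathcal H$.
- An element of $\mathcal H$ that vanishes on an interval is zero.

### The exterior region

For $\tau\ne0$ let $\Gamma_\tau$ be the kernel of $(\tau+i0-\Delta)^{-1}$. In terms of the modified Bessel function $\mathrm K_\nu$,

$$\Gamma_\tau(z)=(2\pi)^{-d/2}|z|^{2-d}k_{d/2-1}(\tau|z|^2),\qquad k_\nu(\sigma)=(\sqrt\sigma)^{\nu}\,\mathrm K_\nu(\sqrt\sigma),\tag{3}$$

where $\sqrt\sigma=i\sqrt{|\sigma|}$ for $\sigma<0$. Let $\Gamma_0$ be the Newtonian kernel.

For $f\in L^\infty_tL^1_x$ with compact spatial support, and $\Psi(\tau,y)$ smooth and compactly supported in $\tau$, write

$$[f,\Psi]=\iint f(t,y)\Big(\int e^{-i\tau t}\Psi(\tau,y)\,d\tau\Big)dy\,dt .$$

For a fixed $\tau$-support, this is bounded by $C\sup(|\Psi|+|\partial_\tau^2\Psi|)$, with $y$ ranging over the spatial support of $f$. For a compact set $K$, let $\Omega(K)$ be the unbounded component of $\mathbb R^d\setminus K$.

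**Lemma 2.2.** Let $u\in\mathcal X_M$, and suppose $f=Lu$ is supported in $\mathbb R\times K$. Then $u$ is smooth on $\mathbb R\times\Omega(K)$. For $x\in\Omega(K)$ we have $u(\cdot,x)\in\mathcal H$ and

$$\sup_t|\partial_x^\alpha u(t,x)|\le M\,C^{|\alpha|+1}|\alpha|!,\tag{4}$$

where $C$ depends only on $d$ and a lower bound for $\operatorname{dist}(x,K)$. Moreover, for $\psi\in C_c^\infty(\mathbb R\setminus\{0\})$,

$$\int u(t,x)\hat\psi(t)\,dt=-[f,\psi(\tau)\Gamma_\tau(x-y)].\tag{5}$$

*Proof.* Suppose $\Phi\in C^1(\mathbb R;H^2)$ and $e^{it\Delta}\Phi(t)$ converges in $L^2$ as $t\to\pm\infty$. Since $u$ is nonradiative, $\int u\Phi\,dx\to0$ at both ends. Therefore

$$\iint f\Phi=\iint u\,(-i\partial_t+\Delta)\Phi.\tag{6}$$

For $\varphi\in C_c^\infty(\mathbb R^d\setminus K)$ take

$$\Phi(t)=\int e^{-i\tau t}\psi(\tau)\,\Gamma_\tau*\varphi\,d\tau=-i\int_0^\infty\hat\psi(t-s)e^{-is\Delta}\varphi\,ds .$$

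The two expressions agree by the resolvent formula. The second shows that (6) applies, and the first gives $(-i\partial_t+\Delta)\Phi=-\hat\psi\varphi$. This proves (5) for a.e. $x\notin K$.

Now let $\psi$ be supported in $\tau<0$, and put $k=\sqrt{-\tau}$. Apply (6) to

$$\Phi=\iint\psi(\tau)Y(\theta)e^{-i\tau t-ik\theta\cdot y}\,d\tau\,d\theta,\qquad Y\in C^\infty(S^{d-1}).$$

This is a solution of $(-i\partial_t+\Delta)\Phi=0$ with Schwartz data. We obtain

$$[f,\psi(\tau)e^{-ik\zeta\cdot y}]=0\tag{7}$$

for $\zeta\in S^{d-1}$. The left side is entire in $\zeta$, so (7) holds on the connected complex sphere $\{\zeta\in\mathbb C^d:\zeta\cdot\zeta=1\}$.

For $z_1>0$, a Fourier transform in the other variables gives the classical formula

$$\Gamma_{-k^2}(z)=\frac{k^{d-2}}{2(2\pi)^{d-1}}\int_{\mathbb R^{d-1}}e^{ik\zeta(\eta)\cdot z}\frac{d\eta}{s(\eta)},\qquad s(\eta)=\sqrt{|\eta|^2-1},\quad\zeta(\eta)=(is(\eta),\eta).$$

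Here $\zeta(\eta)\cdot\zeta(\eta)=1$, and the integral converges absolutely together with its $k$-derivatives. Apply (7) with $\psi$ replaced by $\psi k^{d-2}e^{ik\zeta\cdot x}$. It follows that the right side of (5) vanishes when $x_1>\max_Ky_1$. It is real analytic off $K$, so it vanishes on $\Omega(K)$.

Thus $u$, viewed as an $L^2(\Omega(K))$-valued function, has spectrum in $[0,\infty)$. Its Poisson extension in $t$ is holomorphic and bounded by $M$. For each $t$, the function $(s,x)\mapsto u(t-is,x)$ therefore solves the heat equation on $(-\infty,0)\times\Omega(K)$. The interior analyticity estimates for the heat equation give (4) on letting $s\uparrow0$. Smoothness in $t$ follows from $\partial_tu=i\Delta u$. ∎

### A pointwise representation

Fix a smooth $\chi$ with $\chi(\tau)=0$ for $\tau\le-2$ and $\chi(\tau)=1$ for $\tau\ge-1$. Let $|\alpha|\ge1$.

Since $k_\nu'=-\frac12k_{\nu-1}$, the function $k_\nu$ belongs to $H^1_{\rm loc}(\mathbb R)$ for $\nu\ge1$. It and its derivative decay rapidly at $+\infty$. The kernels in dimensions $d$ and $d+2$ satisfy $\partial_j\Gamma^{(d)}_\tau=-2\pi z_j\Gamma_\tau^{(d+2)}$, so $\partial^\alpha\Gamma_\tau$ involves only $k_\nu$ with $\nu\ge d/2$. Hence $\chi(\tau)\partial^\alpha\Gamma_\tau(z)\in H^1_\tau(\mathbb R)$, locally uniformly in $z\ne0$. Consequently

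$$\chi(\tau)\partial^\alpha\Gamma_\tau(z)=\int e^{-i\tau s}\mathcal E^\alpha(s,z)\,ds,\qquad\int\sup_{z\in Z}|\mathcal E^\alpha(s,z)|\,ds<\infty\tag{8}$$

for every compact $Z\not\ni0$. The supremum may be placed inside the integral by Sobolev embedding in $z$, because the $L^1_s$ bound holds for every $|\alpha|\geq1$.

For $\delta>0$ define

$$T^\alpha_\delta f(t,x)=\delta^{2-d-|\alpha|}\iint\mathcal E^\alpha\Big(s,\frac{x-y}\delta\Big)f(t-\delta^2s,y)\,dy\,ds .$$

**Lemma 2.3.** Let $u$ be a nonradiative wave with $Lu=f_1+f_2$, where $f_1$ and $f_2$ have spatial supports in $\overline{B_r}$ and in a compact set $K'$ respectively. Assume $2r<r_0$ and $\overline{B_{2r_0}}\subset\Omega(K')$. Then for $2r\le|x|\le r_0$, $|\alpha|\ge1$ and every $\delta>0$,

$$\partial^\alpha_x u(t,x)=-T^\alpha_\delta f_1(t,x)-T_1^\alpha f_2(t,x).\tag{9}$$

*Proof.* Removing a closed ball from a connected open subset of $\mathbb R^d$ containing it leaves a connected set. So Lemma 2.2 applies on $r<|x|<2r_0$. Both sides of (9) are bounded and continuous in $t$. By (3) and (8),

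$$\int\hat\psi\,T_\delta^\alpha f_j\,dt=[f_j,\psi(\tau)\chi(\delta^2\tau)\partial^\alpha\Gamma_\tau(x-y)].$$

If $\psi$ is supported in $\tau>0$, the two sides of (9) therefore have the same integral against $\hat\psi$, by (5).

Let $\psi$ be supported in $\tau<0$. Choose $\eta\in C_c^\infty(B_{3r/2})$ equal to $1$ near $\overline{B_r}$. For $3r/2<|x|<2r_0$,

$$[f_1,\psi\Gamma_\tau(x-y)]=\big[u,\psi\,(\Delta_y-\tau)\big(\eta(y)\Gamma_\tau(x-y)\big)\big]=0,$$

because $u(\cdot,y)\in\mathcal H$ on the support of $\nabla\eta$. By (5), the same pairing vanishes for $f_2$. Since $\psi$ is arbitrary, every term of (9) has spectrum in $[0,\infty)$.

The difference of the two sides is thus bounded with spectrum in $\{0\}$, so it is constant in $t$. To identify the constant, average over $[-T,T]$ and let $T\to\infty$ along a subsequence. The averages of $u$ and of $f_1+f_2$ converge weakly to some $u_*\in H^1$ and $f_*\in L^{q'}$, with $\Delta u_*=f_*$. Liouville's theorem gives $\nabla u_*=-\nabla\Gamma_0*f_*$. By (4), the averages of the left side of (9) tend to $\partial^\alpha u_*(x)$. By (8) at $\tau=0$, those of the right side tend to $-\partial^\alpha\Gamma_0*f_*(x)$. So the constant is zero. ∎

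## 3. From constant modulus to a standing wave

**Lemma 3.1.** Let $u$ be as in Lemma 2.2, with $K\subset B_{R-2}$, and put $D=\{|x|>R-1\}$. If $|u(t,x)|=A(x)$ on $\mathbb R\times D$, then $u(t,x)=e^{i\mu t}u(0,x)$ on $\mathbb R\times D$ for some $\mu\ge0$.

*Proof.* We may assume $A\not\equiv0$. Then $\rho=A^2$ is real analytic and positive almost everywhere.

*Step 1: the phase extends across the zeros.* Fix $x_0\in D$. By (4), the functions $u(t,\cdot)$, $\bar u(t,\cdot)$ and their product $\rho$ extend holomorphically to a complex ball about $x_0$ that does not depend on $t$. The extensions are smooth in $t$. Choose a real unit vector $e$ and a small $\delta$ such that $\rho(x+\zeta e)\neq0$ for $|\zeta|=\delta$ and $x$ near $x_0$.

For each such $x$, the zeros of $\zeta\mapsto u(t,x+\zeta e)$ in $|\zeta|<\delta$ lie in a finite set independent of $t$. By Rouché's theorem, their multiplicities are independent of $t$. Hence

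$$h(t,x)=\frac1{2\pi i}\oint_{|\zeta|=\delta}\frac{u(t,x+\zeta e)}{u(0,x+\zeta e)}\frac{d\zeta}\zeta$$

extends $u(t,x)/u(0,x)$ across the zeros. We obtain a unimodular function $h$ on $\mathbb R\times D$. The real function $\phi=-i\bar h\,\partial_th$ is smooth, is analytic in $x$, and satisfies $\partial_tu=i\phi u$.

The equation $Lu=0$ now gives

$$\Delta u=\phi u,\qquad\nabla\cdot(\rho\nabla\phi)=0.\tag{10}$$

For the second identity, note that $\operatorname{Im}(\bar u\nabla u)$ is divergence free and has time derivative $\rho\nabla\phi$.

*Step 2: if $u$ has spectrum in $[\mu,\infty)$ on $D$, then $\phi\ge\mu$.* Suppose $A(x)>0$. The holomorphic extension of $g(t)=e^{-i\mu t}u(t,x)$ is $C^1$ up to the real axis. Its modulus is at most $A(x)$, with equality on the axis. Thus

$$0\ge\partial_s|g(t+is)|^2\big|_{s=0}=-2(\phi-\mu)A^2.$$

The claim follows by continuity. In particular $\phi\ge0$.

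*Step 3: a minimum principle.* Fix $t_0$ and let $\mu=\min_{|x|=R}\phi(t_0,x)\geq0$. The function $w=(\mu-\phi(t_0,\cdot))_+$ is at most $\mu$ and vanishes on $|x|=R$. Testing (10) with $\eta^2w$, for $\eta\in C_c^\infty(\mathbb R^d)$, gives

$$\int_{|x|>R}\rho\,\eta^2|\nabla w|^2\le4\mu^2\int_{|x|>R}\rho|\nabla\eta|^2.$$

Since $\rho$ is integrable, letting $\eta\to1$ gives $w=0$. So $\phi(t_0,x)\ge\mu$ for $|x|\ge R$.

*Step 4: $u$ has spectrum in $[\mu,\infty)$ on $D$.* We may assume $\mu>0$. By (10), $\Delta A\ge\mu A$ wherever $A>0$ and $|x|>R$. Also $A\to0$ at infinity, since $A$ is Lipschitz and square integrable. The maximum principle gives $A\le Ce^{-\sqrt\mu|x|}$.

Let $0<\kappa<\sqrt\mu$, let $\psi\in C_c^\infty((-\kappa^2,\kappa^2))$, and let $Y$ be a spherical harmonic. For $r>R-1$, the function

$$v(t,r)=r^{(d-1)/2}\iint u(t+s,r\theta)\hat\psi(s)Y(\theta)\,ds\,d\theta$$

solves $v_{rr}=-iv_t+c_Yr^{-2}v$. With norms taken in $L^\infty_t$, Bernstein's inequality gives $\|v_t\|\le\kappa^2\|v\|$. By Gronwall's inequality, $N(r)=\kappa\|v\|+\|v_r\|$ satisfies

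$$N(r_1)\le Ce^{\kappa(r_2-r_1)}N(r_2)\qquad(r_1<r_2).$$

But $v$ and $v_{rr}$, and hence $v_r$, are $O(r^{(d-1)/2}e^{-\sqrt\mu r})$. Letting $r_2\to\infty$ gives $v=0$, which proves the claim.

*Step 5: conclusion.* By Steps 2 and 4, $\phi\ge\mu$ on all of $\mathbb R\times D$. Equality holds at some $(t_0,x_0)$ with $|x_0|=R$.

Suppose $\phi(t_0,\cdot)\not\equiv\mu$. The lowest-order Taylor terms of $\phi(t_0,\cdot)-\mu$ and of $\rho$ at $x_0$ are then nonzero, nonnegative homogeneous polynomials, and the first has positive degree. So $\rho\nabla\phi$ has positive flux through small spheres about $x_0$, contradicting (10).

Hence $\phi(t_0,\cdot)$ is identically equal to $\inf_{\mathbb R\times D}\phi$. Since $t_0$ was arbitrary, $\phi$ is constant. ∎

The next lemma is a simple case of the Carleman method of [19, 20]. We include the proof.

**Lemma 3.2.** Let $w$ be a wave supported in $\mathbb R\times B_R$. If $|Lw|\le W|w|$ with $W\in L^\infty_tL^{q/p}_x$, then $w=0$.

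*Proof.* For $\lambda>0$ put $v=e^{\lambda x_1}w$ and $g=e^{\lambda x_1}Lw$. Their spatial Fourier transforms satisfy

$$\partial_t\tilde v=(i\lambda^2-i|\xi|^2+2\lambda\xi_1)\tilde v-i\tilde g.$$

Let $U_s$ be the Fourier multiplier with symbol $\mathbf 1_{\{s\xi_1<0\}}e^{s(i\lambda^2-i|\xi|^2+2\lambda\xi_1)}$. Solving forward for $\xi_1<0$ and backward for $\xi_1>0$ gives

$$v(t)=U_Sv(t-S)+U_{-S}v(t+S)-i\int_{-S}^S\operatorname{sgn}(s)\,U_sg(t-s)\,ds .$$

We have $\|U_s\|_{2\to2}\le1$. In the $\xi_1$ integral defining the kernel, use either van der Corput's lemma or absolute convergence. This gives

$$\|U_s\|_{1\to\infty}\lesssim|s|^{-(d-1)/2}\min\big(|s|^{-1/2},(\lambda|s|)^{-1}\big).$$

So the boundary terms vanish as $S\to\infty$, and interpolation gives $\|U_s\|_{q'\to q}\lesssim|s|^{-\gamma}$. Using the compact support and Hölder's inequality,

$$\|v\|_{L^\infty L^q}\le C_R\int_{\mathbb R}\min\big(|s|^{-\gamma},\lambda^{-1}|s|^{-(d+1)/2}\big)ds\;\|W\|_{L^\infty L^{q/p}}\|v\|_{L^\infty L^q}.$$

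The integral tends to $0$ as $\lambda\to\infty$. Hence $w=0$. ∎

## 4. The main argument

In this section $F(z)=\pm|z|^pz$, with either sign fixed. Let $\mathcal B$ be the complete metric space of smooth $b\ge0$ supported in $\overline{B_1}$, with the $C^\infty$ topology. Fix an integer $n\ge3$, and put $K_n=\{|x|\le n,\ x_1\le-2\}$.

For $b\in\mathcal B$, let $\mathcal N(b)$ be the set of $u\in\mathcal X_n$ such that $Lu-bF(u)$ is supported in $\mathbb R\times K_n$ and

$$\max_{|t|\le n}\int_{|x-3e_1|<1}\big||u(t,x)|^2-|u(0,x)|^2\big|\,dx\ge\frac1n.\tag{11}$$

If $b_j\to b$ uniformly and $u_j\in\mathcal N(b_j)$, then by Lemma 2.1 a subsequence of $u_j$ converges to an element of $\mathcal N(b)$. In particular each $\mathcal N(b)$ is compact, and

$$\mathcal F_n^\pm=\{b\in\mathcal B:\mathcal N(b)\ne\emptyset\}$$

is closed.

**Proposition 4.1.** $\mathcal F_n^\pm$ has empty interior in $\mathcal B$.

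We first compute the field next to a tiny bump. Suppose $\operatorname{supp}b\subset B_1$. Then

$$U(b)=B_1\cap\Omega(K_n\cup\operatorname{supp}b)$$

is open and nonempty. Fix a nonzero radial $\beta\in\mathcal B$ and an integer $m>dq+4$. For a finite set $Z\subset U(b)$ and small $r>0$, put

$$b_r(x)=b(x)+r^{m-5/2}\sum_{z\in Z}\beta\Big(\frac{x-z}r\Big).\tag{12}$$

**Lemma 4.2.** Suppose $u_r\in\mathcal N(b_r)$ and $u_r\to u\in\mathcal N(b)$ along a sequence $r\to0$. Let $z\in Z$ and $z_r=z+3re_1$.

(i) The quantities $\partial_1^ju_r(t,z_r)$ for $0\le j<m$, and $r^{1/2}\partial_1^mu_r(t,z_r)$, are bounded uniformly in $t$ and small $r$.

(ii) There is a real constant $c\neq0$ such that, for every $t$,

$$u_r(t,z_r)\to u(t,z),\qquad r^{1/2}\partial_1^mu_r(t,z_r)\to c\,F(u(t,z)).$$

*Proof.* Translate so that $z=0$. Write $Lu_r=f_1+f_2$, where $f_1=r^{m-5/2}\beta(x/r)F(u_r)$. Lemma 2.3 applies with some $r_0$ independent of $r$. Taking $\delta=|x|$ in (9) gives

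$$|\partial^\alpha u_r(t,x)|\lesssim_\alpha1+r^{2-d-|\alpha|}\|f_1\|_{L^\infty L^1}\qquad(2r\le|x|\le r_0,\ |\alpha|\ge1).\tag{13}$$

*Step 1: crude bounds outside the bump.* The $H^1$ bound gives $\|f_1\|_{L^\infty (L^1\cap L^{q'})}\lesssim r^{m-5/2}$. Put $J=m-d-3$. By (13), the derivatives of $u_r$ of orders $1,\dots,J+2$ are uniformly bounded on $2r\le|x|\le r_0$.

Together with the $L^2$ bound, this shows that $u_r$ is uniformly bounded on that annulus. Since $\partial_tu_r=i\Delta u_r$, it is also uniformly Lipschitz there in $(t,x)$. As $u_r\to u$ and $u$ is continuous near $x=0$, we get

$$u_r(t_r,z_r)\to u(t,0)\quad\text{whenever }t_r\to t.\tag{14}$$

*Step 2: the solution inside the bump.* Let $P(t,\cdot)$ be the Taylor polynomial of degree $J$ of $u_r(t,\cdot)$ at $z_r$. Then $-i\partial_tP$ and $\Delta P$ are the Taylor polynomials of $\Delta u_r$ of degrees $J$ and $J-2$. Hence $LP=O(r^{J-1})$ on $B_{4r}$.

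Every point of the shell $2r\le|x|\le4r$ is joined to $z_r$ within the shell by a path of length $O(r)$. On the shell we therefore have

$$|u_r-P|+r|\nabla(u_r-P)|\lesssim r^{J+1}.$$

Let $\eta\in C_c^\infty(B_4)$ equal $1$ on $B_2$, and put $w=\eta(x/r)(u_r-P)$. Then $Lw=f_1+O(r^{J-1})\mathbf 1_{B_{4r}}$, so $\|Lw\|_{L^\infty L^{q'}}\lesssim r^{J-1}$. In the formula

$$w(t)=e^{i\Delta}w(t-1)-i\int_0^1e^{is\Delta}(Lw)(t-s)\,ds,$$

take the $L^2(B_{4r})$ norm. Use the $L^1\to L^\infty$ estimate for the first term and the Strichartz estimate for the second. This yields

$$\|w\|_{L^\infty L^2}\le Cr^d\|w\|_{L^\infty L^2}+Cr^{J-1}.$$

Thus $\|w\|_{L^\infty L^2}\lesssim r^{J-1}$ for small $r$. Also $\|w\|_{L^\infty L^q}\lesssim1$. By Hölder's inequality and $J-1>d(p+1)$,

$$\int|w|^{p+1}dx\le\Big(\int|w|\Big)^{\frac1{p+1}}\Big(\int|w|^{q}\Big)^{\frac p{p+1}}\lesssim r^{\frac{J-1}{p+1}}=o(r^d).$$

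On $B_r$ we have $u_r=w+u_r(t,z_r)+O(r)$. Consequently

$$\sup_t\int_{B_1}\big|F(u_r(t,ry))-F(u_r(t,z_r))\big|\,dy\to0.\tag{15}$$

*Step 3: sharp bounds and the limit.* By (15), $\|f_1\|_{L^\infty L^1}\lesssim r^{m-5/2+d}$. Now (13) gives $|\partial^\alpha u_r(t,z_r)|\lesssim1+r^{m-1/2-|\alpha|}$, which proves (i).

Finally take $\partial^\alpha=\partial_1^m$ and $\delta=r$ in (9):

$$r^{1/2}\partial_1^mu_r(t,z_r)=-\iint\mathcal E^\alpha(s,3e_1-y)\beta(y)F\big(u_r(t-r^2s,ry)\big)\,dy\,ds+O(r^{1/2}).$$

By (8), (14) and (15), this tends to $cF(u(t,0))$, where

$$c=-\int\partial_1^m\Gamma_0(3e_1-y)\beta(y)\,dy=-\partial_1^m\Gamma_0(3e_1)\int\beta .$$

The second equality is the mean value property. We have $c\ne0$ because $\Gamma_0(se_1)$ is a nonzero multiple of $s^{2-d}$, or of $\log s$ if $d=2$. ∎

*Proof of Proposition 4.1.* Suppose the interior is nonempty. Then there are $b_*\in\mathcal B$, $k$ and $\varepsilon>0$ such that $\mathcal N(b)\ne\emptyset$ for every $b$ in

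$$\mathcal O=\{b\in\mathcal B:\operatorname{supp}b\subset B_1,\ \|b-b_*\|_{C^k}<\varepsilon\}.$$

This set is nonempty, since it contains $b_*(\lambda\,\cdot)$ for $\lambda>1$ close to $1$. Fix an integer $m>\max(dq+4,\,k+3)$. If $b\in\mathcal O$, then the coefficient $b_r$ in (12) lies in $\mathcal O$ for small $r$.

For $j\geq0$ define $G_j(\zeta)=|\zeta|^{jp}F(\zeta)^m$. This function is smooth away from $0$ and positively homogeneous of degree $d_j=jp+m(p+1)>m$. So it is $C^m$ on $\mathbb C=\mathbb R^2$. Euler's identity gives

$$DG_j(\zeta)[F(\zeta)]=\pm d_j\,G_{j+1}(\zeta).\tag{16}$$

Put

$$\mathcal N^j(b)=\{u\in\mathcal N(b):G_i(u(\cdot,x))\in\mathcal H\text{ for all }0\le i<j,\ x\in U(b)\}.$$

By (4), each condition $G_i(u(\cdot,x))\in\mathcal H$ is closed in $u$. Hence these sets are compact.

*Claim: $\mathcal N^j(b)\ne\emptyset$ for all $j\ge0$ and all $b\in\mathcal O$.*

The case $j=0$ is our assumption. Assume the claim for $j$, and fix $b\in\mathcal O$ and a finite set $Z\subset U(b)$. Since $b_r\in\mathcal O$, we may choose $u_r\in\mathcal N^j(b_r)$. Along a sequence $r\to0$ we have $u_r\to u\in\mathcal N(b)$.

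Each $x\in U(b)\setminus Z$ has a fixed neighbourhood contained in $U(b_r)$ for small $r$. By (4), the conditions defining $\mathcal N^j$ pass to the limit at $x$. By continuity they also hold on $Z$. Thus $u\in\mathcal N^j(b)$. We show that in addition

$$G_j(u(\cdot,z))\in\mathcal H\qquad\text{for all }z\in Z.\tag{17}$$

Suppose $j=0$. Differentiating the spectral condition of Lemma 2.2 in $x$ gives $\partial_1^mu_r(\cdot,z_r)\in\mathcal H$. By Lemma 4.2, $F(u(\cdot,z))\in\mathcal H$. Since $\mathcal H$ is an algebra, (17) follows.

Suppose $j\ge1$. Then $G_{j-1}(u_r(\cdot,x))\in\mathcal H$ for all $x$ near $z_r$, so its $x$-derivatives up to order $m$ also belong to $\mathcal H$. The chain rule and Lemma 4.2(i) give, at $x=z_r$,

$$r^{1/2}\partial_1^m\big[G_{j-1}(u_r)\big]=DG_{j-1}(u_r)\big[r^{1/2}\partial_1^mu_r\big]+O(r^{1/2}).$$

By Lemma 4.2 and (16), the right side converges boundedly and pointwise to $\pm c\,d_{j-1}G_j(u(t,z))$. This proves (17).

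The closed subsets $\{u\in\mathcal N^j(b):G_j(u(\cdot,z))\in\mathcal H\}$, indexed by $z\in U(b)$, therefore have the finite intersection property. Their intersection is $\mathcal N^{j+1}(b)$, so it is nonempty. This proves the claim.

Fix $b\in\mathcal O$. By compactness there is $u\in\bigcap_j\mathcal N^j(b)$. Let $x\in U(b)$ and $g=u(\cdot,x)$. Then

$$\varphi(|g|^p)\,F(g)^m\in\mathcal H$$

for every polynomial $\varphi$. By the Weierstrass theorem, this holds for every continuous $\varphi$.

If $|g|$ were not constant, we could take $\varphi(s)=(s-s_0)_+$ with $\inf|g|^p<s_0<\sup|g|^p$. This would give a nonzero element of $\mathcal H$ vanishing on an interval, which is impossible. So $|u|$ is independent of time on $U(b)$. By analyticity in $x$, the same is true on all of $\Omega(K_n\cup\operatorname{supp}b)$. This contradicts (11). ∎

## 5. Proof of Theorem 1

**(a)** By Baire's theorem, there is $b\in\mathcal B$ outside all the sets $\mathcal F_n^\pm$. Let $u$ be a nonradiative solution for $a=a_0+\lambda b$, and give $F$ the sign of $\lambda$.

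For all large $n$, the function $|\lambda|^{1/p}u$ satisfies every condition defining $\mathcal N(b)$ except possibly (11). So it violates (11) for all large $n$. Hence $|u|$ is independent of time on $|x-3e_1|<1$, and by analyticity on the exterior of a large ball. Lemma 3.1 gives $u(t,x)=e^{i\mu t}u(0,x)$ for large $|x|$, with $\mu\ge0$.

For $h\in\mathbb R$, the wave $w(t)=u(t+h)-e^{i\mu h}u(t)$ is then supported in some $\mathbb R\times B_R$. It is a difference of two solutions, so

$$|Lw|\le C\,\mathbf 1_{B_R}\big(1+|u(t+h)|^p+|u(t)|^p\big)|w|.$$

By Lemma 3.2, $w=0$. Thus $u(h)=e^{i\mu h}u(0)$ for all $h$.

**(b)** Compactly supported smooth functions are dense in each of $\mathcal A$, $\mathcal A_+$ and $\mathcal A_-$. If $a_0$ is such a function, then by (a) the coefficient $a_0+\lambda b(\cdot-Te_1)$ is rigid for a fixed large $T$ and all $\lambda\ne0$. Letting $\lambda\to0$ with the appropriate sign proves density.

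Let $\mathcal W_n\subset\mathcal X_n$ consist of the waves $e^{i\mu t}Q$ with $\mu\ge0$. This set is closed. Indeed, $\mu\|Q\|_{H^{-1}}\lesssim n$, so the frequencies stay bounded along any sequence with a nonzero limit.

Hence $\mathcal X_n\setminus\mathcal W_n$ is a countable union of compact sets. For each of these compact sets, the coefficients $a$ for which (1) has a solution in it form a closed set. The non-rigid coefficients are the union of these countably many closed sets. ∎

## 6. Long-time behaviour

The next proposition does not use rigidity. Its proof follows the incoming/outgoing method of Enss [21] and the double Duhamel argument of Tao [6]; compare also [8].

**Proposition 6.1.** Let $a\in\mathcal A$, and let $u$ solve (1) with $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1$ as $t\to\infty$. Put $v(t)=u(t)-e^{it\Delta}u_+$.

Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+\cdot)$ converges locally to a nonradiative solution $U$, and $\nabla v(t_n)\to\nabla U(0)$ in $L^2$. If $d\ge5$, then $v(t_n)\to U(0)$ in $H^1$.

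*Proof.* *Step 1: the limit is nonradiative.* The weak limit $u_+$ exists by (2). As in Lemma 2.1, a subsequence of $u(t_n+\cdot)$ converges locally to a solution $U$. Since free waves tend weakly to zero, $v_n(t):=v(t_n+t)\rightharpoonup U(t)$ for every $t$.

Apply (2) to $v_n$ on $[-t_n,\infty)$. The quantity $\langle e^{-it\Delta}v_n(t),\phi\rangle$ tends to $0$ as $t\to\infty$. At $t=-t_n$ it equals $\langle e^{it_n\Delta}v(0),\phi\rangle=o(1)$. Hence $|\langle e^{-it\Delta}U(t),\phi\rangle|\lesssim_\phi\langle t\rangle^{-1}$, and $U$ is nonradiative.

*Step 2: incoming and outgoing parts.* Let $e$ be a unit vector, and let $\vartheta\in C_c^\infty(\{\xi\cdot e>0\})$ be real. Put

$$P_N=\vartheta(-i\nabla/N),\qquad P_N^\pm=P_N\mathbf 1_{\{\pm x\cdot e>0\}}.$$

For $s\ge0$ and $N\ge N_0>0$ we have

$$\|\langle x\rangle^{-2}e^{\pm is\Delta}P_N^\pm\|_{2\to q}\lesssim_{N_0}N^\gamma\langle Ns\rangle^{-2}.\tag{18}$$

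Indeed, Bernstein's inequality handles the case $Ns\le1$ and the region $|x|\ge cNs$. In the region $|x|<cNs$, with $c$ small, nonstationary phase bounds the kernel of $e^{\pm is\Delta}P_N^\pm$ by $C_jN^d(N|x-y|+N^2s)^{-j}$ for every $j$.

Write $f=Lu$. Duhamel's formula and $e^{-it\Delta}v(t)\rightharpoonup0$ give

$$\begin{aligned}\langle v(t),P_N\phi\rangle={}&\langle v(0),e^{-it\Delta}P_N^-\phi\rangle+i\int_0^\infty\langle f(t+s),e^{is\Delta}P_N^+\phi\rangle\,ds\\&-i\int_0^t\langle f(t-s),e^{-is\Delta}P_N^-\phi\rangle\,ds.\end{aligned}\tag{19}$$

*Step 3: fixed frequencies.* In (19) take $t=t_n$ and $\phi=\phi_n:=P_N(v(t_n)-U(0))$, which tends weakly to zero. The operators in (18) are compact, so both integrals tend to $0$ by dominated convergence. The first term tends to $0$ by (18), after approximating $v(0)$ in $L^2$ by test functions. Thus $\|\phi_n\|_2\to0$.

*Step 4: high frequencies.* By the local theory, $u$ is bounded in $L^{2/\gamma}(I;W^{1,q})$, uniformly over unit intervals $I\subset[0,\infty)$. The Strichartz and Hölder inequalities then give, for $t\ge1$ and $s_0\le1$,

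$$\Big\|\int_0^{s_0}e^{\mp is\Delta}f(t\pm s)\,ds\Big\|_{H^1}\lesssim s_0^{1-\gamma}.$$

For $N\ge1$, split the integrals in (19) at $s_0=N^{-(1-\gamma)/2}$ and use (18) for $s>s_0$. We obtain

$$\sup_{t\ge1}N\|P_Nv(t)\|_2\le N\|P_Nv(0)\|_2+CN^{-(1-\gamma)^2/2}.$$

The right side is square summable over dyadic $N\ge1$.

Choose finitely many $\vartheta$ whose squares sum to at least $1$ on $1\le|\xi|\le2$. The high frequencies of $v(t)$ are then uniformly small in $H^1$. The low frequencies are uniformly small in $\dot H^1$, by the $L^2$ bound. With Step 3, this gives $\nabla v(t_n)\to\nabla U(0)$ in $L^2$.

*Step 5: low frequencies when $d\ge5$.* Choose $r$ with

$$\tfrac12+\tfrac2d<\tfrac1r<\min\big(1,\tfrac1{q'}+\tfrac2d\big).$$

Then $f\in L^\infty L^r$ and $\nu:=d(\frac1r-\frac12)>2$. Let $\Pi$ be a smooth projection to frequencies $|\xi|\lesssim N$, so that $\|\Pi^2e^{is\Delta}\|_{r\to r'}\lesssim(N^{-2}+|s|)^{-\nu}$.

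In $\langle\Pi v(t),\Pi v(t)\rangle$, expand one factor by Duhamel's formula from time $0$. In the resulting integral, expand the other factor from time $+\infty$. This gives

$$\|\Pi v(t)\|_2^2\le|\langle e^{-it\Delta}v(t),\Pi^2v(0)\rangle|+C\int_0^\infty\!\!\int_0^\infty(N^{-2}+s+s')^{-\nu}\,ds\,ds'.$$

The first term tends to $0$ as $t\to\infty$, and the second is $O(N^{2\nu-4})$. Letting $N\to0$ gives convergence in $L^2$. ∎

### Proof of Theorem 2

Let $\Sigma$ be the set of weak limit points of $u(t)$ as $t\to\infty$. It is bounded in $H^1$. By Proposition 6.1 and rigidity, $\Sigma\subset\mathcal S$. The same proposition shows that the distance from $v(t)$ to $\Sigma$ tends to $0$ in $\dot H^1$, and in $H^1$ if $d\ge5$.

Choose $Q(t)\in\Sigma$ realizing this distance up to $o(1)$. The $L^s$ convergence follows from the Gagliardo–Nirenberg inequality.

Suppose $u(t_n)\rightharpoonup Q$. The potential terms of the energy converge, because $V$ and $a$ decay. Since $e^{-it\Delta}v(t)\rightharpoonup0$ in $H^1$, we also have $\|\nabla u(t_n)\|_2^2\to\|\nabla u_+\|_2^2+\|\nabla Q\|_2^2$. This gives the energy identity. ∎

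### Proof of Theorem 3(a)

Choose $r\in[q,2^*)$ so close to $2^*$ that the Strichartz exponent $\ell$, defined by $2/\ell=d/2-d/r$, satisfies $2<\ell<q$. Since $0\le1-q/r<2/d$, Hölder's inequality gives, for some small $\kappa>0$,

$$\|a|u|^pu\|_{r'}\lesssim\|\langle x\rangle^2a\|_\infty\,\|\langle x\rangle^{-\kappa}u\|_r^{p+1}.$$

Suppose $\|\langle x\rangle^{-\kappa}u(t)\|_r\le\varepsilon$ for all $t\ge T$. By the Strichartz estimates, $X=\|u\|_{L^\ell([T,T'];L^r)}$ satisfies

$$X\le C\|u(0)\|_2+C\varepsilon^{q-\ell}X^{\ell-1}.$$

If $\varepsilon$ is small, depending only on bounds for the mass and for $\langle x\rangle^2a$, then $X$ stays bounded as $T'\to\infty$. So $u$ scatters in $L^2$, and by Proposition 6.1 it scatters in $H^1$.

The map $\phi\mapsto\langle x\rangle^{-\kappa}\phi$ is compact from $H^1$ to $L^r$. By Proposition 6.1, any solution that does not scatter forward therefore has a nonradiative limit $U$ with

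$$\|\langle x\rangle^{-\kappa}U(0)\|_r\ge\varepsilon.\tag{20}$$

Let $a\in\mathcal A_+$ be rigid and fix $R$. Suppose $a_j\to a$ in $\mathcal A_+$, and each $a_j$ has a solution with $\|u_j(0)\|_{H^1}\le R$ that does not scatter forward. By conservation of mass and energy, the corresponding limits $U_j$ lie in one set $\mathcal X_M$. They satisfy (20) with one $\varepsilon$.

Lemma 2.1 yields a nonzero nonradiative solution for $a$. By rigidity it equals $e^{i\mu t}Q$ with $\mu\ge0$. Pairing its equation with $Q$ gives

$$\int|\nabla Q|^2+\mu|Q|^2+a|Q|^q=0,$$

which is impossible.

So every rigid $a$ has a neighbourhood in $\mathcal A_+$ on which all data of norm at most $R$ scatter forward. Backward scattering follows by time reversal. With Theorem 1(b), this proves both assertions. ∎

### Proof of Theorem 3(b)

By Theorem 2, it suffices to show that elements of $\mathcal S$ are nonnegative up to a constant phase, and are determined up to phase by their energy.

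Let $Q\in\mathcal S\setminus\{0\}$ have frequency $\mu$, and put

$$\mathfrak h(w)=\int|\nabla w|^2+V|w|^2,\qquad\mathfrak h_Q(w)=\mathfrak h(w)+\int(a|Q|^p+\mu)|w|^2.$$

We have

$$\int(a|Q|^p+\mu)|Q|^2>0.\tag{21}$$

Otherwise $Q$ would solve $(-\Delta+V)Q=0$ and vanish on the open set $\{a>0\}$, contradicting elliptic unique continuation.

The function $Q$ lies in the kernel of $\mathfrak h_Q$. If $\mathfrak h_Q(w)<0$ for some $w$, then (21) shows that $\mathfrak h$ is negative definite on the span of $w$ and $Q$. This contradicts the spectral hypothesis, so $\mathfrak h_Q\ge0$. By simplicity and positivity of ground states, the kernel of $\mathfrak h_Q$ is $\mathbb CQ$, and $Q$ is positive up to a constant phase.

Now let $\tilde Q\in\mathcal S$ have the same energy as $Q$. Exchanging the two if necessary, assume $\|\tilde Q\|_2\le\|Q\|_2$. Convexity of $s\mapsto s^{q/2}$ gives

$$0=2E(\tilde Q)-2E(Q)\ge\mathfrak h_Q(\tilde Q)+\mu\big(\|Q\|_2^2-\|\tilde Q\|_2^2\big)\ge0.$$

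Equality forces $\tilde Q=cQ$ and $\mu(1-|c|^2)=0$. By strict convexity, it also forces $|\tilde Q|=|Q|$ on $\{a>0\}$. By (21), $|c|=1$. ∎
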